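\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\title[Varieties with large fundamental group]
{Abundance for varieties in positive characteristic with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

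\begin{document}

\begin{abstract}
We prove the abundance conjecture, in every dimension and every positive characteristic, for smooth projective varieties with large \'etale fundamental group.
On a finite \'etale cover, the Iitaka fibration is equidimensional and its general fiber is an abelian variety.
Consequently, the \'etale quotients of abelian varieties are exactly the smooth projective varieties with large fundamental group and Kodaira dimension at most zero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{\'Etale quotients of abelian varieties}
Kanemitsu and Watanabe \cite{KW} asked whether a smooth projective variety in positive characteristic with numerically flat tangent bundle is an \'etale quotient of an abelian variety.
Ejiri and Yoshikawa \cite{EY}, extending a theorem of Mehta and Srinivas \cite{MS}, proved this for globally $F$-split varieties.
Global $F$-splitting is not a necessary condition, since it fails for non-ordinary abelian varieties.

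A condition that is necessary was introduced by Koll\'ar \cite{Kol93,Kol95}.
A projective variety $X$ has \emph{large fundamental group} if, for every non-constant morphism $C\to X$ from a smooth projective curve, the map of \'etale fundamental groups $\pi_1(C)\to\pi_1(X)$ has infinite image.
Examples are varieties finite over an abelian variety, \'etale $K(\pi,1)$ varieties, and all varieties finite over these.
Over $\mathbb C$, Koll\'ar conjectured that such varieties are built, up to \'etale covers, from abelian varieties and varieties of general type \cite[4.16, 4.18]{Kol95}.
This leads to the following question.

\begin{question}\label{ques}
Let $X$ be a smooth projective variety in positive characteristic with large fundamental group.
Is $K_X$ semiample, and are the general fibers of the Iitaka fibration \'etale quotients of abelian varieties?
\end{question}

Such an $X$ has no rational curves, so $K_X$ is nef, and the first half of the question is a case of the abundance conjecture.
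In characteristic zero, a proof of abundance was recently given in \cite{OAI}, and the second half then follows from the Beauville--Bogomolov decomposition.
In positive characteristic, abundance has been proved for threefolds when $p>42$ \cite{BWX}.
In arbitrary dimension, the closest results require the Albanese morphism to be large.
For instance, Hacon, Patakfalvi and Zhang \cite{HPZ} showed that a smooth projective variety of Kodaira dimension zero with generically finite Albanese morphism is birational to an abelian variety.
A variety with large fundamental group may have trivial Albanese variety.

We answer Question~\ref{ques} affirmatively. One consequence is the following characterization.

\begin{thm}\label{intro:abelian}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. The following conditions are equivalent:
\begin{enumerate}
\item $X$ is an \'etale quotient of an abelian variety;
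\item $X$ has large fundamental group and $T_X$ is numerically flat;
\item $X$ has large fundamental group and $\kappa(X)\le 0$.
\end{enumerate}
\end{thm}

\subsection{Abundance}
Theorem~\ref{intro:abelian} is deduced from our main theorem.

\begin{thm}\label{intro:main}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, with large fundamental group.
Then $K_X$ is semiample.
Moreover, there are a finite \'etale cover $Y\to X$ and a surjective morphism $f\colon Y\to B$ to a normal projective variety without rational curves such that
\begin{enumerate}
\item $K_Y\sim_\Q f^*N$ for an ample $\Q$-divisor $N$ on $B$,
\item $f$ is equidimensional with irreducible fibers, and
\item the general fiber of $f$ is an abelian variety, possibly a point.
\end{enumerate}
\end{thm}

There is no restriction on $p$ or on the dimension, and $\pi_1(X)$ is not assumed to have any linear representation with infinite image.
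We record one more special case.

\begin{thm}\label{intro:Kpi1}
Let $X$ be a smooth projective \'etale $K(\pi,1)$ variety over an algebraically closed field of characteristic $p>0$.
Then $K_X$ is semiample.
If every morphism from an abelian variety to $X$ is constant, then $K_X$ is ample.
\end{thm}

Koll\'ar's conjectures also concern \emph{generically} large fundamental groups.
We do not treat that case, because the absence of rational curves is used throughout.

The proof studies polarizations $L$ with respect to which $K_X$ is very small.
For these, the curves $C$ with bounded ratio $L\cdot C/\mult_xC$ lie in subvarieties of bounded degree whose canonical divisor is again small (Section~\ref{sec:leaves}).
If an abelian \'etale cover greatly increases the Seshadri constant, a Frobenius determinant then produces a subvariety dominated by a product (Section~\ref{sec:covers}).
Such covers are available because a large finite group has a large abelian subgroup.
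This controls both the base of the nef reduction of $K_X$ (Sections~\ref{sec:big} and~\ref{sec:fib}) and its fibers (Section~\ref{sec:flat}).
Numerical flatness of the tangent bundle of the fibers is an intermediate step.

The Frobenius determinant along a diagonal, and the use of diagonal quotients of powers of a cover, are adapted from ideas in \cite{OAI} and in the work on Calabi--Yau indices from the same collection.
Sections vanishing along the diagonal are also counted in \cite{Xu}.
The gap argument for base loci is due to Ein, K\"uchle and Lazarsfeld \cite{EKL}.
Their differentiation lemma needs characteristic zero, and Lemma~\ref{lem:mult} is our substitute for it.

\section{Preliminary}

\subsection{Conventions}
Until Section~\ref{sec:proofs}, the ground field $k$ is uncountable and algebraically closed of characteristic $p>0$, and $q=p^e$.
An \emph{\'etale cover} is finite and connected.
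We write $\wt V$ for the normalization of $V$, and denote a divisor and its pullbacks by the same letter.
For Weil $\Q$-divisors, $D\preceq D'$ means that $D'-D$ is $\Q$-linearly equivalent to an effective $\Q$-divisor.

A \emph{polarized variety} $(X,L)$ is a normal projective variety \emph{without rational curves}, together with an ample $\Q$-divisor. Put $n=\dim X$.
Then $K_X\cdot A_1\cdots A_{n-1}\ge0$ for all nef divisors $A_j$ by \cite{MM}, and every rational map from a smooth variety to $X$ is a morphism \cite[Corollary~1.44]{Deb}.

We fix a countable algebraically closed field $k_0\subset k$ over which the given data are defined.
A closed point is \emph{very general} if it lies over the generic point of the model over $k_0$.
Any two such points are conjugate under $\mathrm{Aut}(k/k_0)$.
A subvariety is \emph{covering} if it contains a very general point.

A curve $C$ through $x$ is \emph{$r$-small at $x$} if $L\cdot C\le r\mult_xC$.
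The Seshadri constant $\e(L,x)$ is the infimum of the $r$ for which such a curve exists.
For very general $x$ we put
\[
\e(X)=\e(L,x),\quad
w(X)=\sup\{\mult_xD\mid 0\le D\sim_\Q L\},\quad
\delta(X)=\frac{K_X\cdot L^{n-1}}{L^n}\ge0 .
\]
We use the following standard facts freely.
\begin{itemize}
\item We have $L^n\le w(X)^n$, and $\e(X)^d\le L^d\cdot V$ for a covering subvariety $V$ of dimension $d$. If $a<\e(X)$, then large Cartier multiples $mL$ separate $\lfloor am\rfloor$-jets at $x$.
\item The number $\e$ does not decrease on passing to an \'etale cover, to the normalization of a covering subvariety, or to $(X^s,\sum_j\mathrm{pr}_j^*L)$.
\item If $\varphi\colon(X,L)\to(X',L')$ is a morphism with $L-\varphi^*L'$ nef, then the image of an $r$-small curve is an $r$-small curve or a point.
\end{itemize}
Finally, let $V$ be a subvariety of dimension $d>0$ through any point $z$ with $\e(L,z)>c>0$. Then
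\begin{equation}\label{eq:curves}
\text{curves that are $(L^d\cdot V/c^{d-1})$-small at $z$ sweep out a dense subset of $V$.}
\end{equation}
Indeed, take complete intersections of multiples of the ample divisor $L-cE$ on the blow-up of $V$ at $z$.

For sequences, we fix a non-principal ultrafilter on $\mathbb N$.
Limits, the symbols $O(\cdot)$ and $o(\cdot)$, and the words ``almost all $i$'' refer to it.
Varieties in a sequence have bounded dimension, and we often omit the index $i$.

\subsection{Slopes}
For a torsion free sheaf $E$ on $(X,L)$, put $\deg E=c_1(E)\cdot L^{n-1}/L^n$.
Sheaves are considered on the smooth locus when convenient.
For $e\gg0$, the Harder--Narasimhan factors of $F^{e*}E$ are strongly semistable. Their slopes divided by $p^e$ are the \emph{strong slopes} of $E$.
Tensor products of strongly semistable sheaves are strongly semistable.
For these facts, apply \cite[Theorems~2.7 and~6.1]{Lan04a} on a separable alteration \cite{dJ}.
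It follows that if the strong slopes of $E$ lie in $[a,b]$, then those of its $j$-th symmetric, exterior and truncated symmetric powers lie in $[ja,jb]$.

We use Langer's form of the Le Potier--Simpson estimate \cite{Lan04b} as follows.
If $E_m$ are torsion free sheaves of rank at most polynomial in $m$, and $\mu_{\max}(E_m)\le am+o(m)$ with $a>0$, then
\begin{equation}\label{eq:LPS}
h^0(E_m)\le(1+o(1))\,\rk E_m\cdot\frac{(am)^nL^n}{n!}\qquad(m\to\infty).
\end{equation}

The next lemma combines arguments from \cite{MR} and \cite{Lan15}; compare also \cite[Section~3]{JLR}.

\begin{lem}\label{lem:slopes}
The strong slopes of $\Omega_X$ lie in $[-n\delta,n^2\delta]$, where $\delta=\delta(X)$.
\end{lem}

\begin{proof}
Let $\mathcal F\subset T_X$ be a saturated subsheaf closed under brackets and $p$-th powers.
The quotient $X/\mathcal F$ has no rational curves, and its canonical divisor pulls back to $K_X-(p-1)c_1(\mathcal F)$. Hence $\deg\mathcal F\le\delta$.

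Let $\lambda_1>\dots>\lambda_s$ be the strong slopes of $T_X$.
Let $G_j\subset F^{e*}T_X$ be the $j$-th step of the corresponding filtration, with $e$ as small as possible.
Suppose that $e>0$. By Cartier descent, $G_j$ is not preserved by the canonical connection, so
\[
\mathcal F=\ker\bigl(T_X\to\mathcal Hom(G_j,F^{e*}T_X/G_j)\bigr)\neq T_X .
\]
This subsheaf is closed under brackets and $p$-th powers, because the curvature and the $p$-curvature vanish.
Therefore $-2\delta\le\deg(T_X/\mathcal F)\le-p^e(\lambda_j-\lambda_{j+1})$, and $\lambda_j-\lambda_{j+1}\le\delta$.

Assume that $\lambda_1>n\delta$.
Since $\lambda_s\le0$, there is a first $j$ with $\lambda_j-\lambda_{j+1}>\delta$, and $\lambda_j>0$.
By the above, $G_j\subset T_X$.
The maps from $\bigwedge^2G_j$ and $F^*G_j$ to $T_X/G_j$ vanish by comparison of strong slopes.
So $G_j$ is closed under brackets and $p$-th powers, although $\deg G_j\ge\lambda_1>\delta$.
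This contradiction gives the lower bound. The upper bound follows from $\deg\Omega_X=\delta$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $0\to\mathcal U_m\to\sO_X^{\oplus h_m}\to\mathcal W_m\to0$ be exact, where the sheaves $\mathcal W_m$ satisfy the hypotheses of \eqref{eq:LPS}.
For an integer $b>0$ and divisible $m$, the global sections of $\mathcal U_m(bmL)$ generate a subsheaf of corank at most
$((1+a/b)^n-1+o(1))\rk\mathcal W_m$.
\end{lem}

\begin{proof}
Put $v=h^0(bmL)$.
By \eqref{eq:LPS}, $h^0(\mathcal U_m(bmL))\ge v\bigl(h_m-((1+a/b)^n+o(1))\rk\mathcal W_m\bigr)$.
On the other hand, a subsheaf of rank $\rho$ of $\sO_X(bmL)^{\oplus h_m}$ has at most $\rho v$ independent sections.
\end{proof}

\subsection{Bounds for canonical divisors}
For a Cartier divisor $M$, the fiber of $F^e_*\sO_X(M)$ at a smooth point $z$ is $\sO_X(M)/\m_z^{[q]}$.
Filtering $F^{e*}F^e_*\sO_X(M)$ by powers of the ideal of the diagonal gives
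\begin{equation}\label{eq:det}
q^{-n}c_1(F^e_*\sO_X(M))\sim_\Q\frac1qM+\frac{q-1}{2q}K_X .
\end{equation}

\begin{lem}\label{lem:K}
We have $K_X\preceq cL$ for every rational number $c>n(\delta(X)+2n/\e(X))$.
\end{lem}

\begin{proof}
We may assume $n\ge2$.
If $m/q$ tends to a number greater than $n/\e(X)$, then $F^e_*\sO_X(mL)$ is generically globally generated for $q\gg0$.
By \eqref{eq:det}, for every rational $\lambda>2n/\e(X)$ there is an effective divisor $D=\sum a_jD_j\sim_\Q K_X+\lambda L$, with $a_j>0$.

For a Weil divisor $G$, Mumford's intersection theory at the points of codimension two defines a $\Q$-divisor class $G|_{\wt D_j}$.
It is effective if $G\ge0$ does not contain $D_j$.
Put $\langle G\rangle_j=G|_{\wt D_j}\cdot L^{n-2}$.
The different is effective \cite[2.34--2.35]{Kol13} and $\wt D_j$ has no rational curves. Hence
\[
0\le\langle K_X+D_j\rangle_j\le(1+1/a_j)\langle D\rangle_j .
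\]
Let $s>0$ be rational and $m$ divisible.
Pass from $0$ to $msD$ by adding one prime divisor at a time, staying within bounded distance of the ray spanned by $D$.
When $D_j$ is added to $G$, the quotient $H^0(mL-G)/H^0(mL-G-D_j)$ embeds in the sections of a rank one sheaf on $\wt D_j$.
This sheaf has slope at most $m+O(1)$, because $\langle D\rangle_j\ge0$.
By \eqref{eq:LPS},
\[
\mathrm{vol}(L-sD)\ge L^n-ns\,D\cdot L^{n-1}=(1-ns(\delta(X)+\lambda))L^n .
\]
Thus $K_X\preceq D\preceq s^{-1}L$ whenever $s^{-1}>n(\delta(X)+\lambda)$.
\end{proof}

The following is a form of $F$-adjunction \cite{Sch}.

\begin{lem}\label{lem:adj}
Let $M$ be $\Q$-Cartier with $M-K_X\sim_\Q G\ge0$.
Let $V\not\subset G\cup\mathrm{Sing}\,X$ be an irreducible component of the base locus of a non-empty linear system $\mathfrak d\subset|D|$, all of whose members have multiplicity at least $\mu>0$ along $V$.
Then there is a real number $c\in(0,n/\mu]$ such that, for every ample $\Q$-divisor $A$ and every rational $c'$ close enough to $c$,
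\[
K_{\wt V}\preceq(M+c'D+A)|_{\wt V}.
\]
\end{lem}

\begin{proof}
Let $P$ be the maximal ideal of the regular local ring $\sO_{X,V}$, and let $\mathfrak a$ be the base ideal in this ring. Then $P^l\subset\mathfrak a$ for some $l$.
Let $a_q$ be the largest integer with $\mathfrak a^{a_q}\not\subset P^{[q]}$.
The numbers $a_q/q$ have a limit point $c\in[1/l,n/\mu]$.

Take a product of $a_q$ equations of members of $\mathfrak d$ that does not lie in $P^{[q]}$.
After multiplying it by fewer than $l$ equations of $V$ of a fixed degree, we obtain an element of $(P^{[q]}:P)\setminus P^{[q]}$.
Using $G$, we also find Cartier divisors $M_q$, with $M_q-(q-1)M$ in a finite set, and sections of $M_q+(1-q)K_X$ that do not vanish along $V$.
The product of these sections corresponds to a map
\[
F^e_*\sO_X(-M_q-a_qD-A_q)\to\sO_X,
\]
with $A_q$ in a finite set.
By Fedder's lemma it induces a non-zero map on $V$, and this extends to $\wt V$ \cite[1.2.E(4)]{BK}.
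By duality on $\wt V$ we get $(q-1)K_{\wt V}\preceq M_q+a_qD+A_q$.
Now divide by $q-1$ and let $q$ grow.
\end{proof}

\section{Leaves of small curves}\label{sec:leaves}

This section collects the small curves through a very general point into one subvariety.
Let $(X,L)$ be a polarized variety of dimension $n$.
We denote by $B_r(x)$ the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_xD>r$.
It increases with $r$ and contains every curve that is $r$-small at $x$.

\begin{lem}\label{lem:mult}
There is an integer $C_n$, depending only on $n$, with the following property.
Let $r>0$ be rational with $C_nr\delta(X)\le1$.
Let $x$ and $y$ be very general points with $y\in B_r(x)$, and let $0\le D\sim_\Q L$.
If one of $\mult_xD$ and $\mult_yD$ is at least $C_nr$, then the other exceeds half of it.
\end{lem}

\begin{proof}
Choose positive integers $b$ and then $s$ such that
\begin{equation}\label{eq:bs}
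(1+3/b)^n(1+b/s)^n<1+2^{-n}.
\end{equation}
Put $t=s+b$ and $C_n=n^2t$. By rescaling $L$ we may assume $r=1$.

Let $U_x(a,u)\subset H^0(amL)$ be the space of sections of order at least $um$ at $x$.
Put $R(a,u)=\lim m^{-n}\codim U_x(a,u)$, the limit being taken over divisible $m$.
This limit exists, as it is a difference of volumes on the blow-up of $x$, and it is the same at all very general points.
The function $R$ is positive, homogeneous of degree $n$, and non-decreasing in $a$.
Hence $R(2,t)\le(t/s)^nR(2,s)$.

Let $\mathcal U$ and $\mathcal W$ be the kernel and image of the map from $H^0(2mL)\otimes\sO_X$ to the bundle of $(tm-1)$-jets of $2mL$.
By Lemma~\ref{lem:slopes}, $\mu_{\max}(\mathcal W)\le3m$.
A section of $\mathcal U(bmL)$ is a section
\[
\Theta\in H^0(X\times X,\,bmL\boxtimes2mL)
\]
of order at least $tm$ along the diagonal.
By Lemma~\ref{lem:kernel}, the sections $\Theta(y,\cdot)\in U_y(2,t)$ span a subspace of $H^0(2mL)$ of codimension at most $((1+3/b)^nR(2,t)+o(1))m^n$.

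Expand $\Theta$ at $x$ in the second variable.
A Taylor coefficient of order less than $sm$ is a section of $bmL$ in the first variable, of order greater than $bm$ at $x$.
It therefore vanishes at $y\in B_1(x)$.
This says that $\Theta(y,\cdot)\in U_x(2,s)$. By \eqref{eq:bs},
\begin{equation}\label{eq:joint}
\limsup m^{-n}\codim\bigl(U_x(2,s)\cap U_y(2,s)\bigr)<(1+2^{-n})R(2,s).
\end{equation}

Suppose that $\mult_xD\ge s$ and $\mult_yD\le\frac12\mult_xD$.
After shrinking $D$ by a scalar and adding a divisor that misses $x$ and $y$, we may assume $\mult_xD=s$.
Let $\sigma$ be an equation of $mD$. Then $\sigma H^0(mL)\subset U_x(2,s)$, and $\sigma\tau\in U_y(2,s)$ forces $\tau\in U_y(1,s/2)$.
So the left side of \eqref{eq:joint} is at least $R(2,s)+R(1,s/2)=(1+2^{-n})R(2,s)$, a contradiction.
The other case is the same, since \eqref{eq:joint} is symmetric in $x$ and $y$.
\end{proof}

\begin{defn}
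A \emph{leaf} at a very general point $x$ is a subvariety $V\ni x$, defined over an algebraically closed field $k_1$ with $k_0\subset k_1\subset\overline{k_0(x)}$, such that $x$ is very general in $V$ over $k_1$.
\end{defn}

A leaf $V$ is smooth at $x$, and a leaf of $\wt V$ at $x$ gives a leaf of $X$.
By conjugation, a leaf at one very general point gives a leaf at every other.

\begin{lem}\label{lem:step}
Let $r>0$ and $\Lambda\ge2C_n$ be rational, with $C_n\Lambda^nr\delta(X)\le1$ and $w(X)>\Lambda^nr$.
Let $M$ be $\Q$-Cartier with $K_X\preceq M$.
Then there is a leaf $V\ne X$ at a very general point that contains every curve which is $r$-small at this point. With $d=\dim V$, it satisfies
\[
L^d\cdot V\le\Bigl(\frac2{\Lambda r}\Bigr)^{n-d}L^n,\qquad
K_{\wt V}\preceq M+\frac{3n}{\Lambda r}L .
\]
\end{lem}

\begin{proof}
The sets $B_{\Lambda^jr}(x)$ for $0\le j\le n$ are proper closed subsets containing $x$.
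Choose an increasing chain of their components through $x$.
Two consecutive members coincide, so for some $\rho=\Lambda^jr$ with $j<n$ there is a common component $V$ of $B_\rho(x)$ and $B_{\Lambda\rho}(x)$.

Let $y\in V$ be very general over $\overline{k_0(x)}$. Then $y$ is very general in $X$, and Lemma~\ref{lem:mult} gives
\[
V\subset B_{\Lambda\rho/2}(y)\subset B_{\Lambda\rho}(x).
\]
Thus $V$ is a component of $B_{\Lambda\rho/2}(y)$, and the only one through $y$.
So $V$ contains every curve that is $r$-small at $y$.
It is defined over $\overline{k_0(x)}\cap\overline{k_0(y)}$, so it is a leaf at $y$.

For divisible $m$, the members of $|mL|$ of multiplicity greater than $m\Lambda\rho$ at $x$ have base locus $B_{\Lambda\rho}(x)$.
By Lemma~\ref{lem:mult}, they have multiplicity greater than $m\Lambda\rho/2$ along $V$.
The two inequalities follow from B\'ezout's theorem and Lemma~\ref{lem:adj}.
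\end{proof}

\begin{prop}\label{prop:leaves}
Let $(X_i,L_i)$ be polarized varieties with $K_{X_i}\preceq o(1)L_i$, and let $x_i$ be very general points.
Then there are leaves $\Gamma_i$ at $x_i$, possibly points, such that
\begin{enumerate}
\item $w(\wt\Gamma_i)=O(1)$ and $K_{\wt\Gamma_i}\preceq o(1)L_i$, and
\item for each $r$ and almost all $i$, every curve that is $r$-small at $x_i$ lies in $\Gamma_i$.
\end{enumerate}
In particular, $\Gamma_i$ has bounded degree, and $\dim\Gamma_i>0$ if $\e(X_i)=O(1)$.
\end{prop}

\begin{proof}
If $w(X_i)=O(1)$, take $\Gamma_i=X_i$.
Otherwise apply Lemma~\ref{lem:step} with $r=\Lambda$ tending to infinity slowly enough.
Then use induction on the dimension for the normalizations of the resulting leaves.
\end{proof}

\section{Abelian covers}\label{sec:covers}

In this section $(V_i,L_i)$ are polarized varieties of dimension $n>0$, and $Y_i\to V_i$ are Galois \'etale covers with \emph{abelian} groups $G_i$, whose orders may be divisible by $p$.
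Omitting $i$, we put $Z_s=Y^s/G$, where $G$ acts diagonally.
This is an \'etale cover of $V^s$, which we polarize by $L^{(s)}=\sum_j\mathrm{pr}_j^*L$.
We have $Z_1=V$, and the projection $Z_{s+1}\to Z_s$ has fiber $Y$.

\begin{prop}\label{prop:frob}
Suppose that $K_V\preceq o(1)L$ and that $w(V)\le w$ for a rational constant $w$.
Then for each $s\ge2$ we have $\e(Z_s)\le4nws^2$ for almost all $i$.
\end{prop}

\begin{proof}
Put $\lambda=1/(4sw)$. Fix $i$ such that $K_V\preceq\eta L$, where $\eta>0$ is small in terms of $n$, $s$ and $w$, and suppose that $\lambda\e(Z_s)>ns$.
Take $q\gg0$ and $m=\lambda q+O(1)$ with $mL$ Cartier.
Then $E=F^e_*\sO_{Z_s}(mL^{(s)})$, of rank $\rho=q^{ns}$, is generically globally generated.
Let $D$ be the divisor of a non-zero wedge product of $\rho$ global sections.

Since $G$ is abelian, the preimage in $Z_s$ of the small diagonal of $V^s$ is a disjoint union of copies $\Delta$ of $V$.
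On the smooth locus, $\sO(mL^{(s)})/I_\Delta^{[q]}$ is filtered by truncated symmetric powers of $\Omega_V^{\oplus(s-1)}$ twisted by $smL$.
These have degree less than $nsq$ and total rank $q^{n(s-1)}$.
By Lemma~\ref{lem:slopes} and \eqref{eq:LPS}, the number of independent sections of this sheaf is at most
\[
(1+o(1))\,\rho\,(s\lambda+n^3s\eta)^nw^n<\rho/2 .
\]
Evaluation of $H^0(E)$ at a smooth point $z\in\Delta$ factors through these sections. Hence $\mult_zD\ge\rho/2$.

Push $D$ forward to $V^s$ and divide by $\rho\deg(Z_s/V^s)$.
By \eqref{eq:det} and $K_V\preceq\eta L$, we obtain an effective divisor $\Q$-linearly equivalent to $(\lambda+\eta)L^{(s)}$.
It has multiplicity at least $1/2$ at $(x,\dots,x)$ for very general $x$.

On the other hand, $H^0(V^s,lL^{(s)})=H^0(V,lL)^{\otimes s}$.
Choosing a basis of $H^0(V,lL)$ with linearly independent leading forms at $x$, we see that a non-zero section has order at most $slw$ at $(x,\dots,x)$.
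Thus $1/2\le s(\lambda+\eta)w=1/4+s\eta w$, which is absurd.
\end{proof}

\begin{defn}
A covering subvariety $Z$ of positive dimension is \emph{split} if there is a morphism $g\colon S\times T\to Z$, with $S$ and $T$ smooth projective varieties, whose restrictions to general $S\times\{t\}$ and general $\{s\}\times T$ are both surjective.
\end{defn}

\begin{thm}\label{thm:split}
Suppose that $\e(V)\delta(V)\to0$ and $\e(Y)/\e(V)\to\infty$.
Then for almost all $i$ there is a split subvariety $Z\subset V$, of some dimension $d$, with $L^d\cdot Z=O(\e(V)^d)$.
\end{thm}

\begin{proof}
Take a counterexample of the smallest dimension $n$, and rescale so that $1\le\e(V)\le2$.
Applying Lemma~\ref{lem:K} to $Y$ and pushing forward gives $K_V\preceq o(1)L$.
Choose very general points $z_s\in Z_s$ compatible with the projections.
Let $\Gamma_s\subset Z_s$ be the leaf at $z_s$ given by Proposition~\ref{prop:leaves}.

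\smallskip\noindent\emph{Step 1.}
We have $\e(Z_{s+1})\ge1$, and $\Gamma_{s+1}$ has bounded degree.
By \eqref{eq:curves} it is swept out by curves that are $O(1)$-small at $z_{s+1}$, unless it is a point.
So its image $\Gamma'$ in $Z_s$ lies in $\Gamma_s$.

Let $\Phi$ be a component through $z_{s+1}$ of a fiber of $\Gamma_{s+1}\to\Gamma'$. It is a covering subvariety of $Y$, so
\[
\deg\Gamma_{s+1}\ge\deg\Phi\cdot\deg\Gamma'\ge\e(Y)^{\dim\Phi}.
\]
Since $\e(Y)\to\infty$, the map $\Gamma_{s+1}\to\Gamma'$ is generically finite.
The factors can be forgotten in any order. Hence each of the $s$ projections $\Gamma_s\to V$ is generically finite onto its image.

\smallskip\noindent\emph{Step 2.}
Suppose that $\dim\Gamma_s>0$.
Then $\wt\Gamma_s$, with a component of the pullback of the $G$-cover $Y^s\to Z_s$, satisfies the hypotheses of the theorem.
A split subvariety of $\wt\Gamma_s$ projects to a split subvariety of $V$ of the same dimension and no larger degree.
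So $\wt\Gamma_s$ is again a counterexample, and $\dim\Gamma_s=n$.

For $s=1$ this gives $\Gamma_1=V$. We have thus shown that
\begin{equation}\label{eq:noncollapse}
\text{$w/\e$ is bounded for every counterexample of dimension $n$.}
\end{equation}
Proposition~\ref{prop:frob} now gives a constant $c$ such that, for each $s$, we have $\e(Z_s)<cs^2$ for almost all $i$.
Hence $\dim\Gamma_s=n$ and $\e(\wt\Gamma_s)\le cs^2$.

\smallskip\noindent\emph{Step 3.}
The limits over $i$ of $w(\wt\Gamma_s)/\e(\wt\Gamma_s)$ are bounded independently of $s$.
Otherwise a diagonal sequence of the $\wt\Gamma_s$ would be a counterexample violating \eqref{eq:noncollapse}.
Therefore
\[
\deg(\Gamma_s\to V)\le w(\wt\Gamma_s)^n\le c's^{2n}
\]
for almost all $i$, with $c'$ independent of $s$.
The left side is a product of $s-1$ positive integers.
So there is an $s$ such that $\Gamma_{s+1}\to\Gamma_s$ is birational for almost all $i$.

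\smallskip\noindent\emph{Step 4.}
The last projection now gives a dominant rational map $\gamma\colon\Gamma_s\dashrightarrow V$.
Let $k_1\subset\overline{k_0(z_s)}$ be the algebraic closure of the field of definition of $\Gamma_s$ over $k_0$.
Spread $\gamma$ out to a rational map $g\colon\Gamma_s\times T\dashrightarrow V$ over $k_1$.
The point $\gamma(z_s)$ is the last coordinate of $z_{s+1}$, so it is very general over $\overline{k_0(z_s)}$.
Hence $g(z_s,\cdot)$ is dominant as well.

On replacing $\Gamma_s$ and $T$ by smooth projective alterations, $g$ becomes a morphism.
So $V$ itself is split. It has bounded degree by \eqref{eq:noncollapse}, which is a contradiction.
\end{proof}

\section{A criterion for bigness}\label{sec:big}

The following theorem will be applied to the base of the nef reduction.

\begin{thm}\label{thm:big}
Let $B$ be a normal projective variety such that every normal variety of positive dimension that is finite over $B$ has infinite fundamental group.
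Let $N$ be a nef Cartier divisor with $K_B\preceq cN$ for some rational $c>0$.
If $N\cdot C>0$ for every covering curve $C$, then $N$ is big.
\end{thm}

\begin{proof}
Note that $B$ has no rational curves.
Write $\nu(V)$ for the numerical dimension of $N|_V$.
Let $\theta$ be the minimum of $\nu(V)/\dim V$ over the covering subvarieties of positive dimension.
Then $\theta>0$. We assume $\theta<1$ and seek a contradiction.

Fix an ample Cartier divisor $H$ and put
\[
L_t=t^{-\theta}(H+tN),
\]
where $t\to\infty$ through integers for which $t^\theta$ is an integer.
Consider the varieties $W$ of positive dimension obtained from $B$ by repeatedly taking \'etale covers and normalizations of covering subvarieties.
With $d=\dim W$ and $\nu=\nu(W)$, we have
\begin{equation}\label{eq:deg}
L_t^d\cdot W\ge t^{\nu-\theta d}\,(N^\nu H^{d-\nu}\cdot W)\ge1 .
\end{equation}
Call $W$ \emph{good} if $\nu=\theta d$ and $K_W\cdot N^\nu H^{d-\nu-1}\le0$.

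Suppose that $W_t$ is a sequence with $L_t^d\cdot W_t=O(1)$ and $K_{W_t}\preceq O(1)L_t$.
By \eqref{eq:deg}, $\nu=\theta d$ and $N^\nu H^{d-\nu}\cdot W_t$ is bounded.
The integer $K_{W_t}\cdot N^\nu H^{d-\nu-1}$ is then at most $O(t^{-\theta})$.
So $W_t$ is good for almost all $t$.

\smallskip\noindent\emph{Step 1: good varieties exist.}
We have $K_B\preceq o(1)L_t$.
Also $\e_t=\e(B,L_t)$ is bounded, because a subvariety computing $\theta$ has bounded degree.
Apply Proposition~\ref{prop:leaves} to rational multiples of $L_t$ close to $L_t/\e_t$.
We get leaves $\Gamma_t$ of dimension $d>0$ with $L_t^d\cdot\Gamma_t=O(\e_t^d)$ and $K_{\wt\Gamma_t}\preceq o(1/\e_t)L_t$.
By \eqref{eq:deg}, $\e_t$ is bounded away from zero. So $\wt\Gamma_t$ is good for almost all $t$.

\smallskip\noindent\emph{Step 2: there is a split subvariety $Z$ with $\nu(Z)=\theta\dim Z$.}
Fix a good $W$ of the smallest dimension $d$, and let $Y$ be an \'etale cover of $W$.
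Then $Y$ is good, so $\delta(Y,L_t)=O(t^{\theta-1})$ and $L_t^d\cdot Y=O(1)$.
Moreover $\e(Y,L_t)\ge\e_t$, so Lemma~\ref{lem:K} gives $K_Y\preceq O(1)L_t$.
We claim that
\begin{equation}\label{eq:unif}
w(Y,L_t)\le2(2C_d)^d\,\e(Y,L_t)\quad\text{for almost all }t.
\end{equation}
Otherwise apply Lemma~\ref{lem:step} with $\Lambda=2C_d$ and $\e(Y,L_t)<r\le2\e(Y,L_t)$.
We get proper leaves of positive dimension, with bounded degree and with $K\preceq O(1)L_t$.
Their normalizations are good, which contradicts the choice of $d$.

The order of a finite group is bounded in terms of the largest order of an abelian subgroup, because a maximal abelian normal subgroup of a Sylow subgroup is its own centralizer there.
Since $\pi_1(W)$ is infinite, there are Galois \'etale covers $Y_i\to W$ whose groups have abelian subgroups $G_i$ with $|G_i|\to\infty$.
Put $V_i=Y_i/G_i$, and polarize by $L_{t_i}$, where $t_i$ satisfies \eqref{eq:unif} and is very large in terms of $Y_i$.
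Then $\e(V_i)\delta(V_i)\to0$ and
\[
\e(V_i)\le|G_i|^{-1/d}w(Y_i)=o(\e(Y_i)).
\]
Theorem~\ref{thm:split} gives split subvarieties $Z_i\subset V_i$ of degree $O(\e(V_i)^{\dim Z_i})$.
The number $\e(V_i,L_t)$ has a bound independent of $t$.
So if the $t_i$ are large enough, \eqref{eq:deg} forces $\nu(Z_i)=\theta\dim Z_i$ for almost all $i$.

\smallskip\noindent\emph{Step 3: the contradiction.}
Let $g\colon S\times T\to Z$ exhibit such a split subvariety. Now write $d=\dim Z$ and $\nu=\theta d$.
After cutting by general hyperplanes, we may assume that $\dim S=d$ and that $T$ is a curve.
Let $N_S$ be the restriction of $g^*N$ to a general $S\times\{t\}$. It has numerical dimension $\nu$.
Let $a>0$ be the degree of $g^*N$ on $\{s\}\times T$.
We have
\[
g^*N\equiv N_S+a\phi+\gamma,
\]
where $\phi=[S\times\{t\}]$ and $\gamma$ is pulled back from the normalized Poincar\'e bundle by a morphism $u\colon S\to\mathrm{Jac}(T)$.
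Let $\Theta$ be the pullback to $S$ of a theta divisor.
Recall that $\gamma\phi\equiv0$ and $\gamma^2\equiv-2\Theta\phi$.
Pushing the relation $(g^*N)^{\nu+1}\equiv0$ forward to $S$ gives
\[
aN_S^\nu\equiv\nu N_S^{\nu-1}\Theta .
\]
Hence $b=\dim u(S)$ is positive, and $N_S^\nu\Theta\equiv0$.

Let $A$ be ample on $S$.
Then $(A+lN_S)^d$ grows like $l^\nu$, whereas $\Theta\cdot(A+lN_S)^{d-1}=O(l^{\nu-1})$.
By Siu's inequality, $A+lN_S-\eta l\Theta$ is big for some $\eta>0$ and all $l\gg0$.
Thus $(A+lN_S+\eta l\Theta)^d\le2^d(A+lN_S)^d=O(l^\nu)$, and so $N_S^j\Theta^b\equiv0$ whenever $j+b>\nu$.

It follows that $b\le\nu<d$, and that a component $\Phi$ of a very general fiber of $u$ has $\nu(\Phi)\le\nu-b$.
Its image in $B$ is a covering subvariety of dimension $d-b$.
But $(\nu-b)/(d-b)<\theta$, which contradicts the definition of $\theta$.
\end{proof}

\section{Abelian fibrations}\label{sec:fib}

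In this section and the next, $X$ is a smooth projective variety with large fundamental group, and $H$ is a very ample divisor on $X$.
An \emph{almost holomorphic fibration} of $X$ is a proper morphism $f\colon X^\circ\to U$ from a dense open subset, with $f_*\sO_{X^\circ}=\sO_U$.
It induces one on every \'etale cover of $X$ by Stein factorization.

\begin{lem}\label{lem:alb}
Let $Y$ be a normal variety finite over $X$. If $\pi_1(Y)$ has abelian image in $\pi_1(X)$, then the Albanese morphism of $Y$ is finite.
\end{lem}

\begin{proof}
Here $\Alb(Y)$ is the dual of $(\Pic^0_Y)_{\rm red}$.
We have $\Hom(\pi_1(Y),\Z/m)=\Hom(\mu_m,\Pic^\tau_Y)$ for all $m$, and $\Pic^\tau_Y/(\Pic^0_Y)_{\rm red}$ is finite.
So $\pi_1(Y)^{\rm ab}\to\pi_1(\Alb(Y))$ has finite kernel.
The fundamental group of a contracted curve would therefore have finite image in $\pi_1(X)$.
\end{proof}

The following proposition replaces Koll\'ar's analysis of abelian fibrations over $\mathbb C$ \cite[Section~6]{Kol93}.

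\begin{prop}\label{prop:fib}
Suppose that $X$ has an almost holomorphic fibration whose general fiber $F$ is an abelian variety of dimension $d>0$.
\begin{enumerate}
\item It extends to an equidimensional morphism $f\colon X\to B$ onto a normal projective variety. There are a smooth alteration $T\to B$, an abelian scheme $\mathcal A\to T$ and a $B$-morphism $g\colon\mathcal A\to X$. The morphism $g$ maps every fiber finitely onto a fiber of $f$, and a general fiber isomorphically.
\item We have $K_X\sim_\Q f^*N$ for a $\Q$-Cartier divisor $N$ with $K_B\preceq N$. If $K_X\equiv0$ and $B$ has no rational curves, then we can take $\mathcal A=A\times T$.
\item After $X$ is replaced by an \'etale cover, every normal variety of positive dimension that is finite over $B$ has infinite fundamental group.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $B$ be the normalization in $k(U)$ of the closure of the family of fibers in the Chow variety of $X$.
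Let $X'\subset X\times B$ be the closure of the graph. Its fibers over $B$ are the supports of the cycles.
By Gabber's lemma \cite{Del} and \cite{dJ}, there is a smooth projective alteration $T\to B$ over which the generic fiber acquires a point and extends to a semi-abelian scheme $\mathcal A$.
The rational map $g\colon\mathcal A\dashrightarrow X$ is a morphism.

Suppose that some $\mathcal A_\tau$ has a non-trivial toric part.
Restrict to a general smooth curve through $\tau$, with function field $K$.
Let $\overline R\subset\overline K$ be a valuation ring over the local ring of $\tau$.
The group $\mathcal A(\overline K)/\mathcal A(\overline R)$ is a directed union of component groups of N\'eron models.
Each of these is finite and generated by $d$ elements, so the union is countable.

For a representative $a$ of a coset, the map $v\mapsto g(a+v)$ extends to a morphism from $\mathcal A$ after a finite base change of the curve.
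It contracts the translates of the torus in $\mathcal A_\tau$.
So the points of this coset specialize into a subvariety of $X$ of dimension less than $d$.
But every closed point of the $d$-dimensional limit cycle is the specialization of a point of $\mathcal A(\overline K)$, and $k$ is uncountable.
This contradiction shows that $\mathcal A$ is an abelian scheme.
On each fiber $g^*H$ is nef and big, hence ample.

It remains to show that $X'\to X$ is finite, and so an isomorphism.
If not, there is a smooth complete curve $C\to T$ along which $g(\mathcal A_\tau)$ varies, and a section of $\mathcal A_C$ contracted by $g$.
Take this section as the origin, and put $M=g^*H+[-1]^*g^*H$.
Then $M$ is symmetric and trivial on the origin, so $[m]^*M\sim m^2M$.
Hence $M$ has degree zero on every torsion multisection, and so does its nef summand $g^*H$.
Thus $g$ contracts all torsion multisections.
Since torsion points are dense, $g(\mathcal A_\tau)$ does not vary, which is a contradiction.

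(2) The divisor $K_X$ is trivial on the generic fiber, and all fibers are irreducible of dimension $d$.
So $K_X\sim_\Q f^*N$ for a Weil $\Q$-divisor $N$.
Taking the norm from a complete intersection in $X$ that is finite over $B$ shows that $N$ is $\Q$-Cartier.

Over a big open subset of $B$, the scheme $X\times_BT$ is integral and Gorenstein, and $\mathcal A$ is its normalization.
There we have $\omega_{\mathcal A/T}\subset g^*\omega_{X/B}$.
Let $\lambda$ be the Hodge line bundle of $\mathcal A/T$, and write $h\colon T\to B$. It follows that
\[
h_*\lambda\preceq(\deg h)(N-K_B).
\]
The bundle $\lambda$ is semiample, and it is torsion only if $\mathcal A$ is isotrivial \cite[V.2]{FC}.
This gives $K_B\preceq N$.
If $N\equiv0$ and $B$ has no rational curves, then $h_*\lambda$ has degree zero, so $\lambda$ is torsion.
Then $\mathcal A$ becomes a product after a further alteration.

(3) Let $R$ be the image of $\pi_1(F)$ in $\pi_1(X)$. It is an abelian normal subgroup.
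Let $I_b$ be the image of $\pi_1(X_b)$ in $Q=\pi_1(X)/R$.
Each $\mathcal A_\tau\to X$ lifts to every cover defined by an open subgroup of $Q$.
By (1) applied to that cover, the connected components of the preimage of $X_b$ are irreducible, so they are images of such lifts.
Hence $|I_b|\le\deg(\mathcal A_\tau\to(X_b)_{\rm red})\le H^d\cdot F$.

Over a dense open subset of any subvariety of $B$, the reduced fibers form a flat family with geometrically reduced fibers after a purely inseparable base change.
Specialization of fundamental groups is surjective in such a family \cite[X.2.4]{SGA}.
By noetherian induction, there are finitely many finite subgroups of $Q$ such that each $I_b$ is conjugate into one of them.
Pass to an open normal subgroup of $Q$ that meets them trivially. Then all $I_b$ are trivial.
Every finite quotient of $Q$ now acts freely on the base of the corresponding cover, so $\pi_1(X)\to Q$ factors through $\pi_1(B)$.

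Suppose that $V\to B$ is finite, where $V$ is normal, of positive dimension and with finite fundamental group. We may assume that $V$ is simply connected.
Let $Y$ be the normalization of the component of $X\times_BV$ that dominates $V$.
Then $\pi_1(Y)$ maps into $R$, so $Y\to\Alb(Y)$ is finite by Lemma~\ref{lem:alb}.
By (1), the general fibers of $Y\to V$ map onto translates of one abelian subvariety $A_0$ of dimension $d$.

The morphism $Y\to\Alb(Y)/A_0$ is not constant. It contracts the general fibers of $Y\to V$, and hence all fibers, by equidimensionality.
So it factors through the Stein factorization $V'$ of $Y\to V$, and $\pi_1(V')$ is infinite.
But $V'\to V$ is purely inseparable, which is a contradiction.
\end{proof}

\section{Fibers with numerically trivial canonical divisor}\label{sec:flat}

This section shows that fibers on which $K_X$ is numerically trivial are \'etale quotients of abelian varieties.
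The first task is to prove that their tangent bundles are numerically flat, that is, nef with nef dual.
For the growth of Seshadri constants in \'etale towers over $\mathbb C$, compare \cite{DD}.

\begin{prop}\label{prop:flat}
Let $F$ be a very general fiber of an almost holomorphic fibration $f\colon X^\circ\to U$, where $U$ may be a point.
Suppose that $\dim F>0$ and $K_X|_F\equiv0$.
Let $X_i\to X$ be a cofinal tower of Galois \'etale covers, and let $Y_i$ be a connected component of the preimage of $F$ in $X_i$.
\begin{enumerate}
\item We have $\e(Y_i,H)\to\infty$.
\item The fiber $F$ is smooth and $T_F$ is numerically flat.
\item If $\pi_1(F)$ is virtually abelian, then $Y_i$ is an abelian variety for $i\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $F$ were not normal, then by \cite{Tan} the canonical divisor of the normalization of $F_{\rm red}$ would be the pullback of $K_X$ minus a non-zero effective divisor.
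This is impossible without rational curves. So $F$ is normal and $K_F\equiv0$.

(1) Otherwise Proposition~\ref{prop:leaves} gives curves of bounded degree in all $X_i$.
The images in $X$ of the curves in $X_i$ with this degree bound form a decreasing sequence of non-empty constructible subsets of a Chow variety.
Since $k$ is uncountable, some curve belongs to all of them.
The fundamental group of its normalization has finite image in $\pi_1(X)$, a contradiction.

(2) Put $E=\Omega_X|_F$.
On the smooth locus of $F$ it is an extension of $\Omega_F$ by a trivial bundle.
By Lemma~\ref{lem:slopes}, it is strongly semistable of slope zero.

\begin{claim}\label{claim}
For every $\eta>0$ there are a cover $Y=Y_i$ and arbitrarily large integers $j$ and $l\le\eta j$ with the following property. The sections of $\mathrm{Sym}^jE(lH)$ on $Y$ generate a subsheaf of rank $r'\ge(1-\eta)r$, where $r=\rk\mathrm{Sym}^jE$.
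\end{claim}

To prove this, fix a large integer $b$, then an integer $a\ge(1+b+b^2)/\eta$, and then $Y$ with $\e(Y)>2a$.
Let $m\gg0$ and $t=am$.
Sections of $mH$ on $Y$ separate $2t$-jets at a general point, and they extend to the preimage in $X_i$ of an affine neighborhood of $f(F)$.
By Nakayama's lemma over $\sO_U$, finitely many sections on this preimage separate the $2t$-jets \emph{of $X_i$} at that point.

Restrict the jet bundles of $mH$ on $X_i$ to $Y$.
Apply Lemma~\ref{lem:kernel} to the map that sends these sections to their $(t-1)$-jets.
Its kernel maps generically onto $\mathcal G=(I^t/I^{2t})(mH)|_Y$, where $I$ is the ideal of the diagonal of $X_i$.
The rank of $\mathcal G$ is at least the rank of the bundle of $(t-1)$-jets.
So the sections of $\mathcal G(bmH)$ generate a subsheaf of rank at least $(1-O(1/b))\rk\mathcal G$, and
\[
h^0(\mathcal G((b+b^2)mH))\ge(1-O(1/b))\rk\mathcal G\cdot h^0(b^2mH).
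\]
The same inequality holds for one of the graded pieces $\mathrm{Sym}^jE(lH)$, where $t\le j<2t$ and $l=(1+b+b^2)m$.
Applying \eqref{eq:LPS} to the subsheaf generated by its sections proves Claim~\ref{claim}.

Suppose that $E$ is not nef.
Take a smooth alteration $F'\to F$. Put $P=\mathbb P(E|_{F'})$, with tautological divisor $\xi$, and take a curve $C\subset P$ with $\xi\cdot C<0$.
Consider a section of $j\xi+lH$ on an \'etale cover of $P$, with multiplicity $\mu$ along a component of the preimage of $C$.
Its leading term is a non-zero section of $\mathrm{Sym}^\mu\Omega_P(j\xi+lH)$ on that component.
If $A$ is ample and $T_P(A)$ is globally generated, this gives $(\mu A+j\xi+lH)\cdot C\ge0$.
So for small $\eta$ we have $\mu\ge cj$, with $c>0$ independent of $\eta$ and of the cover.

Fix a point of $C$, lying over $z\in F'$.
Choose a local frame $e_1,\dots,e_n$ of $E$ at $z$ such that $e_2,\dots,e_n$ vanish at the chosen point.
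In each section from Claim~\ref{claim}, the coefficient of a monomial $e^\alpha$ has order at least $cj-(j-\alpha_1)$ at every point over $z$.
A fixed positive proportion of the monomials satisfy $j-\alpha_1\le cj/2$.
Hence, for small $\eta$, a non-zero wedge product $\sigma$ of $r'$ sections has order at least $c'jr$ at every point over $z$. Here $c'>0$ is again independent of $\eta$.

Fix a smooth curve $C_0\subset F'$ through $z$ and a very general point. We may choose $\sigma$ non-zero over $C_0$.
Let $A_0$ be an ample divisor on $C_0$ with $E|_{C_0}(A_0)$ globally generated.
Since $\det E\equiv0$, the bundle $\bigwedge^{r'}\mathrm{Sym}^jE$ on $C_0$ is $\bigwedge^{r-r'}(\mathrm{Sym}^jE)^\vee$ up to a twist of degree zero.
So it embeds in a sum of line bundles of degree $(r-r')j\deg A_0$.
Counting the zeros of $\sigma$ over $C_0$ and dividing by the degree of the cover, we get
\[
c'jr\le\eta jr\,(\deg A_0+H\cdot C_0).
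\]
This fails for small $\eta$. Thus $E$ is nef, and hence numerically flat.

A non-zero section of a numerically flat bundle has no zeros.
Applying this to the top exterior power of $f^*\Omega_U|_F\to E$ shows that $f$ is smooth along $F$.
The quotient $\Omega_F$ is then numerically flat.

(3) For $i\gg0$ the image of $\pi_1(Y_i)$ in $\pi_1(X)$ is abelian, so $Y_i\to\Alb(Y_i)$ is finite by Lemma~\ref{lem:alb}.
Pullback of global $1$-forms along this map is injective \cite{Igu}, and by (2) a non-zero $1$-form on $Y_i$ has no zeros.
So the map is \'etale, and $Y_i$ is an abelian variety.
\end{proof}

Let $(Y,L)$ be a smooth polarized variety with numerically flat tangent bundle, let $0\le D\sim_\Q L$, and let $C$ be a curve through any point $z$. Then
\begin{equation}\label{eq:ELN}
\mult_zD-\mult_CD\le\frac{L\cdot C}{\mult_zC}.
\end{equation}
Indeed, as in \cite{ELN}, the leading term of $mD$ along $C$ is a non-zero section of $\mathrm{Sym}^\mu\Omega_Y(mL)|_C$, where $\mu=m\mult_CD$. It has order at least $m\mult_zD-\mu$ at $z$.

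\begin{lem}\label{lem:allpoints}
Suppose that $K_X\equiv0$, and put $n=\dim X$.
If $Y\to X$ is a Galois \'etale cover with $\e=\e(Y,H)$ large enough, then $\e(H,z)\ge\e/12n$ at every point $z\in Y$.
\end{lem}

\begin{proof}
Take $q\gg0$ and an integer $m$ between $2nq/\e$ and $3nq/\e$.
Then $F^e_*\sO_Y(mH)$ is generically globally generated.
Let $c_z$ be the corank of $H^0(Y,mH)\to\sO_Y/\m_z^{[q]}$. It is constant on the Galois orbit of $z$.
Push the divisor of a non-zero wedge product of $q^n$ sections forward to $X$, and divide by the degree of the cover.
By \eqref{eq:det}, the result is numerically $q^{n-1}mH$, and it has multiplicity at least $c_z$ at the image of $z$.
Hence $c_z\le3nq^n(H^n\cdot X)/\e$.

Suppose that a curve $C$ is $(\e/12n)$-small at $z$.
By Proposition~\ref{prop:flat} and \eqref{eq:ELN}, a section of $mH$ of order $j\in[q/2,q)$ at $z$ has multiplicity at least $q/4$ along $C$.
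Its leading form therefore vanishes to order at least $q/4$ at a fixed tangent direction of $C$.
Summing these conditions over $j$, and using $\m_z^{[q]}\subset\m_z^q$, gives $c_z\ge c(n)q^n$ with $c(n)>0$.
This is impossible when $\e$ is large.
\end{proof}

\begin{thm}\label{thm:Ktrivial}
If $X$ has large fundamental group and $K_X\equiv0$, then $\pi_1(X)$ is virtually abelian.
\end{thm}

\begin{proof}
We use induction on $n=\dim X$, and replace $X$ by \'etale covers freely.

\smallskip\noindent\emph{Case 1: some \'etale cover has an almost holomorphic fibration with fibers of dimension $0<d<n$.}
By induction and Proposition~\ref{prop:flat}, we may assume that the general fiber $F$ is an abelian variety.
By Proposition~\ref{prop:fib} (3) and (2), we may assume that there is a generically finite surjection $g\colon A\times T\to X$ which restricts to isomorphisms $\varphi_\tau$ from general $A\times\{\tau\}$ onto fibers.
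We may also assume that $g$ is surjective on fundamental groups.
Then $\rho\colon\pi_1(A)\to\pi_1(X)$ has infinite central image $R$.

Define $u\colon X\to A$ by summing the $A$-coordinates over the fibers of $g$, with multiplicities.
For general $\tau_0$, the map $u\circ\varphi_{\tau_0}$ is a translate of an endomorphism $\gamma$ of $A$.
This $\gamma$ is the sum of the linear parts of $\deg g$ automorphisms of the form $\varphi_\tau^{-1}\varphi_{\tau_0}$.
All $\varphi_\tau$ induce $\rho$, so $\rho\circ\gamma_*=(\deg g)\rho$.
This is non-zero, since $R$ is infinite and topologically finitely generated.
Hence $A'=\gamma(A)\ne0$.

Compose $u$ with a homomorphism $A\to A'$ that restricts to an isogeny of $A'$.
We obtain $X\to A'$ such that $F$ surjects onto $A'$.
By Proposition~\ref{prop:flat} and induction, a very general fiber $F'$ of its Stein factorization is smooth and has virtually abelian fundamental group.
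By the homotopy exact sequence over a dense open subset of the base, $R$ and the image of $\pi_1(F')$ generate an open subgroup of $\pi_1(X)$.
As $R$ is central, we are done.

\smallskip\noindent\emph{Case 2: no \'etale cover has such a fibration.}
We first prove the following statement.
\begin{itemize}
\item[$(*)$] Let $(Y_i,L_i)$ be polarized \'etale covers of $X$ with $\e(L_i,z)>c>0$ at all points $z$. If they have covering subvarieties of positive dimension and bounded degree, then $w(Y_i)=O(1)$.
\end{itemize}
Consider the closure, in the Chow variety, of the family of conjugates of such a subvariety.
Its members are connected and have a bounded number of components, all of bounded degree.
By \cite[IV.4.16]{Kol96} the family has an almost holomorphic quotient, which must be a point here.
So any two points are joined by a chain of at most $2^n$ members.
By \eqref{eq:curves} and \eqref{eq:ELN}, the multiplicity of an effective divisor $D\sim_\Q L_i$ changes by a bounded amount along such a chain.
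Joining a point to a point outside $D$ proves $(*)$.

Let $Y_i\to X$ be a cofinal Galois tower.
Polarize $Y_i$ by a rational multiple $L_i$ of $H$ with $1\le\e(Y_i)\le2$.
By Proposition~\ref{prop:flat}~(1), Lemma~\ref{lem:allpoints} and Proposition~\ref{prop:leaves}, the statement $(*)$ applies, so $w(Y_i)=O(1)$.
Choose abelian subgroups $G_i$ of the Galois groups with $|G_i|\to\infty$.
Then $\e(Y_i/G_i)\le|G_i|^{-1/n}w(Y_i)\to0$.
By Theorem~\ref{thm:split}, we may assume that $X$ contains a split subvariety $Z$.

The group $\pi_1(\wt Z)$ has two commuting open subgroups, so its image $R$ in $\pi_1(X)$ is virtually abelian.
Let $K$ be a finitely generated extension of $k_0$ over which $\wt Z\to X$ is defined.
The model $\wt Z_K$ dominates the model of $X$ over $k_0$.
So the image of $\pi_1(\wt Z_K)$ is an open subgroup of $\pi_1(X)$ in which $R$ is normal.
We may therefore assume that $R$ is normal in $\pi_1(X)$.

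Now $\wt Z$ lifts to all covers defined by open normal subgroups containing $R$.
By $(*)$ with the polarization $H$, these covers have bounded degree.
Hence $R$ has finite index in $\pi_1(X)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Largeness of the fundamental group is preserved by extensions of the algebraically closed ground field.
Indeed, a smooth curve over the extension can be specialized to one over the ground field, and specialization of fundamental groups is surjective.
The conclusion descends, since \'etale covers do and $f$ is given by a pluricanonical system.
So we may assume that $k$ is uncountable.
Semiampleness descends along finite covers of normal varieties, so we may replace $X$ by \'etale covers.

By Mori's theorem $K_X$ is nef.
Its nef reduction \cite[Theorem~2.9]{CTX} is an almost holomorphic fibration with the following properties.
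The divisor $K_X$ is numerically trivial on the general fiber, and it is positive on every curve through a very general point that is not contracted.

If the general fiber is a point, put $B=X$ and $N=K_X$.
Otherwise, by Proposition~\ref{prop:flat} and Theorem~\ref{thm:Ktrivial}, we may assume that it is an abelian variety, and we apply Proposition~\ref{prop:fib}.
In both cases we obtain $f\colon X\to B$ satisfying (2) and (3), with $K_X\sim_\Q f^*N$ and $K_B\preceq N$.
The variety $B$ and a Cartier multiple of $N$ satisfy the hypotheses of Theorem~\ref{thm:big}.
Hence $B$ has no rational curves and $N$ is big.

It remains to show that $N$ is ample. The argument is in the spirit of \cite{CTX}.
Suppose that it is not, and let $A$ be a small ample $\Q$-divisor on $B$.
Let $S$ be an irreducible component of the stable base locus of $N-A$.
By \cite{CMM}, the numerical dimension $\nu$ of $N|_S$ is less than $s=\dim S$.
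Let $V$ be the component of $f^{-1}(S)$ that dominates $S$.
It is a component of the base locus of $|mf^*(N-A)|$ for divisible $m$.

Let $H$ be ample on $X$ and let $d$ be the relative dimension of $f$.
On $\wt V$ consider the curve class $\beta=H^dN^\nu A^{s-\nu-1}$.
It satisfies $N\cdot\beta=0$ and $A\cdot\beta>0$.
Lemma~\ref{lem:adj} with $M=K_X$ gives a number $c>0$ with
\[
K_{\wt V}\cdot\beta\le(N+c(N-A))\cdot\beta<0 .
\]
This is impossible, because $\wt V$ has no rational curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:abelian}]
An abelian variety has large fundamental group and trivial tangent bundle, which gives (1)$\Rightarrow$(2).
If $T_X$ is numerically flat then $K_X\equiv0$, which gives (2)$\Rightarrow$(3).
Under (3), the base $B$ in Theorem~\ref{intro:main} has dimension $\kappa(X)\le0$. So it is a point and $Y$ is an abelian variety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:Kpi1}]
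Let $\ell\ne p$ be a prime and let $H$ be ample.
For every $m$, the class of $H$ in $H^2(X,\Z/\ell^m)$ comes from $H^2(\pi_1(X),\Z/\ell^m)$.
Let $C\to X$ be a morphism from a smooth projective curve such that $\pi_1(C)$ has finite image.
After an \'etale cover of $C$, the image is trivial.
Then the degree of $H$ on $C$ is divisible by every $\ell^m$, so $C\to X$ is constant.
Thus $X$ has large fundamental group and Theorem~\ref{intro:main} applies.
If every morphism from an abelian variety to $X$ is constant, then $f$ is finite and $K_X$ is ample.
\end{proof}

\end{document}
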